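\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\oR}{\mathbb R}
\newcommand{\oF}{\mathbb F}
\newcommand{\oE}{\mathbb E}
\newcommand{\MK}{\mathcal K}
\newcommand{\MS}{\mathcal S}
\newcommand{\ee}{\mathrm e}
\DeclareMathOperator{\COP}{COP}
\DeclareMathOperator{\STAB}{STAB}
\DeclareMathOperator{\sxc}{sxc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\supp}{Supp}
\DeclareMathOperator{\sg}{sign}
\newcommand{\psdrank}{\operatorname{rank}_{\mathrm{psd}}}

\title{Optimality of Parrilo's conic approximations and the size of semidefinite bounds for the stability number of a graph}
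\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Baek and Vargas (2026) proved that the bounds $\vartheta^{(r)}(G)$ of de Klerk and Pasechnik are exact at order $\alpha(G)-1$. Hence one of Parrilo's approximations of the copositive cone, of size $(n/k)^{O(k)}$, gives the stability number of all graphs with $n$ nodes and $\alpha(G)\le k$. We show that this size is optimal among all semidefinite approximations of the copositive cone, even if one only asks for an almost trivial bound. For every $\varepsilon>0$ there is $c>0$ such that, once $k$ and $n/k$ exceed a constant, any inner approximation with a semidefinite lift of size $(n/k)^{ck}$ gives a bound larger than $n^{1-\varepsilon}$ for some graph with $\alpha(G)\le k$. We also treat relaxations of the stable set polytope, which may be tailored to the graph. At the same size their worst-case approximation ratio is at least $(n/k)^{1/2-\varepsilon}$, and the exponent $1/2$ is best possible. This closes the gap between $\omega(1)$ and $O(\sqrt n)$ left by Bazzi, Fiorini, Pokutta and Svensson, for both linear and semidefinite programs, up to the factor $n^\varepsilon$. In the two settings, approximation ratio $\rho$ costs size $\exp(n/\rho^{1+o(1)})$ and $\exp(n/\rho^{2+o(1)})$, respectively. No complexity assumption is used.
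\end{abstract}

\noindent\textbf{Keywords} stable set problem $\cdot$ copositive matrix $\cdot$ semidefinite lift $\cdot$ sum-of-squares polynomial $\cdot$ positive semidefinite rank

\noindent\textbf{AMS subject classification} 05C69; 68Q17; 90C22; 90C27

\section{Introduction}

The {\em stability number} $\alpha(G)$ of a graph $G=(V=[n],E)$ is the largest number of pairwise non-adjacent nodes in $G$. Many of the strongest tractable upper bounds for it come from semidefinite programming. In this paper we determine how large a semidefinite relaxation has to be in order to approximate $\alpha(G)$ within a given ratio.

Let $\COP_n=\{M\in\MS^n: x^TMx\ge0 \text{ for all } x\in\oR^n_+\}$ be the copositive cone. Based on the theorem of Motzkin and Straus \cite{MS}, de Klerk and Pasechnik \cite{dKP} showed that
\begin{equation}\label{eq-cop}
\alpha(G)=\min\{t: t(I+A_G)-J\in\COP_n\},
\end{equation}
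where $A_G$ is the adjacency matrix of $G$ and $J$ is the all-ones matrix. So every convex cone $\MK\subseteq\COP_n$ provides an upper bound
\begin{equation}\label{eq-thetaK}
\vartheta_\MK(G):=\inf\{t: t(I+A_G)-J\in\MK\}\ \ge\ \alpha(G),
\end{equation}
with $\inf\emptyset=\infty$. The bound $\vartheta^{(r)}(G)$ of \cite{dKP} corresponds to the cone of Parrilo \cite{Parrilo}
\[
\MK^{(r)}_n=\Big\{M\in\MS^n: \Big(\sum_{i}x_i^2\Big)^r\sum_{i,j}M_{ij}x_i^2x_j^2\ \text{ is a sum of squares}\Big\}.
\]
It was conjectured in \cite{dKP} that
\begin{equation}\label{eq-dKP}
\vartheta^{(r)}(G)=\alpha(G)\quad\text{for } r\ge\alpha(G)-1.
\end{equation}
Laurent and Vargas \cite{LV} studied exactness at orders $0$ and $1$, and showed that Parrilo's cones do not cover $\COP_n$ for $n\ge6$. Schweighofer and Vargas \cite{SV} proved that $\vartheta^{(r)}(G)$ always has finite convergence, and Baek and Vargas \cite{BV} recently proved (\ref{eq-dKP}).

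This tells us what Parrilo's cones achieve, but not whether other cones could achieve it more cheaply. A {\em semidefinite lift of size $r$} of a convex set $P$ is a description of $P$ as an affine image of an affine section of the positive semidefinite cone $\MS^r_+$. We write $\sxc(P)$ for the least size of such a lift. A linear extended formulation with $r$ inequalities is a special case. For $n\ge5$ the cone $\COP_n$ has no lift at all \cite{BKT}. On the other hand, using Gram matrices indexed by the monomials of degree $k+1$, one gets
\begin{equation}\label{eq-sizeK}
\sxc\big(\MK_n^{(k-1)}\big)\le\binom{n+k}{k+1}\le\Big(\frac{2\ee n}{k}\Big)^{k+1}\quad\text{for }1\le k\le n,
\end{equation}
and by (\ref{eq-dKP}) this cone is exact for all graphs with $\alpha(G)\le k$. This size is comparable to the cost of listing all sets of $k+1$ nodes.

\begin{question}\label{q1}
Is there a cone $\MK\subseteq\COP_n$ with a much smaller lift, whose bound $\vartheta_\MK(G)$ is exact, or at least well below $n$, for all graphs with $\alpha(G)\le k$?
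\end{question}

In Question \ref{q1} one cone has to serve all graphs. One may instead fix $G$ and design a relaxation of its stable set polytope $\STAB(G)$, to be used for all node weights. There is then no restriction on how the relaxation is found, and this helps: Bazzi, Fiorini, Pokutta and Svensson \cite{Bazzi}, building on \cite{FJ}, showed that every graph has a linear relaxation of size $O(n)$ with approximation ratio $O(\sqrt n)$. They also showed that linear and semidefinite relaxations of polynomial size cannot always achieve a constant ratio.

\begin{question}\label{q2}
For a given size, what is the least $\rho$ such that every graph $G$ on $n$ nodes admits a convex set $P$ with a lift of that size and $\STAB(G)\subseteq P\subseteq\rho\cdot\STAB(G)$?
\end{question}

\paragraph*{Main results.}
Fix $\varepsilon>0$ and assume that $k$ and $n/k$ are larger than a constant. This constant and the constant $c>0$ below depend only on $\varepsilon$.

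The answer to Question \ref{q1} is negative. If $\MK\subseteq\COP_n$ and $\sxc(\MK)\le(n/k)^{ck}$, then there is a graph $G$ on $n$ nodes with
\[
\alpha(G)\le k\quad\text{and}\quad \vartheta_\MK(G)>k\,(n/k)^{1-\varepsilon}\ge n^{1-\varepsilon}
\]
(Theorem \ref{theo-cop}). Together with (\ref{eq-dKP}) and (\ref{eq-sizeK}) this shows a threshold behaviour. At size $(n/k)^{O(k)}$ Parrilo's cones are exact for all these graphs. If the exponent is lowered by a suitable constant factor, then in the worst case no cone improves the trivial bound $n$ by a factor $(n/k)^\varepsilon$.

For Question \ref{q2} we construct graphs for which every relaxation of size $(n/k)^{ck}$ has ratio more than $(n/k)^{1/2-\varepsilon}$ (Theorem \ref{theo-stab}), while every graph has a linear relaxation of size $(n/k)^{O(k)}$ with ratio $O(\sqrt{n/k})$ (Proposition \ref{prop-upper}).

In particular, the best ratios at polynomial size are $n^{1-o(1)}$ and $n^{1/2-o(1)}$, respectively, and in both settings every constant ratio requires size $2^{\Omega(n)}$. Corollary \ref{cor-ratio} gives the whole trade-off. We also deduce that the approximation scheme of Bomze and de Klerk \cite{BdK} for standard quadratic programs has optimal size, up to a constant factor in the exponent (Corollary \ref{cor-stqp}). Our graphs come from a random construction, and we make no attempt to optimize $c$.

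\paragraph*{Earlier lower bounds.}
Under complexity assumptions, $\alpha(G)$ cannot be approximated efficiently within $n^{1-\varepsilon}$ \cite{Hastad}, and enumeration is essentially optimal for small $k$ \cite{GapETH}. Theorem \ref{theo-cop} can be seen as an unconditional counterpart of these results for semidefinite programs. For the Lasserre hierarchy, gaps $n^{1-o(1)}$ were shown by Tulsiani \cite{Tulsiani}. For linear programs whose feasible region does not depend on the graph, Braverman and Moitra \cite{BM}, improving on \cite{BFPS}, showed that ratio $n^{1-\varepsilon}$ requires size $2^{\Omega(n^\varepsilon)}$. The matrices behind that bound have small semidefinite factorizations, so it does not carry over to semidefinite programs; see Remark \ref{rem-cor} for our result in their setting. For linear relaxations of $\STAB(G)$, the results of \cite{Bazzi,KMR} give size $2^{n^{\Omega(1)}}$ for constant ratio, and \cite{GJW} gives size $2^{\Omega(n/\log n)}$ for ratio $1$. To our knowledge, Theorem \ref{theo-stab} is new already for linear programs.

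Lee, Raghavendra and Steurer \cite{LRS} were the first to turn lower bounds on sum-of-squares degree into lower bounds for arbitrary semidefinite lifts. Exponential lower bounds have recently been obtained for the perfect matching polytope \cite{OAI} and, by Kothari and Lin \cite{KL}, for constraint satisfaction problems.

\paragraph*{Ingredients of the proofs.}
Our main tool, Theorem \ref{theo-lift}, belongs to this last line of work. It follows the plan of \cite{LRS}, which is to write a positive semidefinite factor as the square of a function that is close to having low degree. What we need from it is quantitative. It replaces each variable, with values in an alphabet of size $q$, by only $O(\log q)$ copies in our application. With $q^{\Omega(1)}$ copies our construction would miss the exponent $1/2$. To reach the exponent $1$ we apply, after this replacement, a linearity test whose answers are short and do not depend on the graph. The test and its analysis are adapted from \cite{ST,HW,Khot}, and the graphs are conflict graphs in the sense of \cite{FGLSS}.

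\paragraph*{Organization of the paper.}
Section \ref{sec-prel} collects facts on lifts, matrix entropies and pseudo-expectations. In Section \ref{sec-lift} we prove the lower bound on the positive semidefinite rank, and in Section \ref{sec-system} we construct the system of equations to which it is applied. Question \ref{q2} is answered in Section \ref{sec-stab} and Question \ref{q1} in Section \ref{sec-cop}.

\paragraph*{Notation.}
For $S\subseteq V$, the vector $\mathbf 1_S$ is the incidence vector of $S$, $G[S]$ is the induced subgraph and $e_G(S)$ is its number of edges. The polytope $\STAB(G)$ is the convex hull of the vectors $\mathbf 1_S$ with $S$ stable. We write $\MS^r$ for the real symmetric matrices of order $r$. For matrices, $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ are the trace inner product and the Frobenius norm. Expectations are uniform unless stated otherwise.

Throughout, $\oF$ is the field with $q=2^s$ elements and $\Tr:\oF\to\oF_2$ is its trace. For $u,z\in\oF^N$ we set $\chi_u(z)=(-1)^{\Tr(u\cdot z)}$ and $|u|=|\supp(u)|$. Every function $h$ on $\oF^N$ has a unique expansion $h=\sum_u\widehat h(u)\chi_u$, and its {\em degree} is the largest $|u|$ with $\widehat h(u)\ne0$. A function that depends on $t$ coordinates has degree at most $t$.

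\section{Preliminaries on semidefinite lifts and pseudo-expectations}\label{sec-prel}

The {\em positive semidefinite rank} $\psdrank(M)$ of a finite nonnegative matrix $M$ is the least $r$ for which one can write $M(x,y)=\tr(A(x)B(y))$ with $A(x),B(y)\in\MS^r_+$. It does not change under transposition or positive scaling of columns, and it grows by at most $1$ if a nonnegative constant is added to each column. Its link to lifts is well known.

\begin{lemma}[\cite{FMPTW,GPT}]\label{lem-fact}
Let $P$ be a convex set, let $p_x$ be finitely many points of $P$ and let $\ell_y$ be finitely many affine functions that are nonnegative on $P$. Then the matrix $(\ell_y(p_x))$ has positive semidefinite rank at most $\sxc(P)+1$.
\end{lemma}

\begin{proof}
Write $P=\pi(\MS^r_+\cap\mathcal L)$ with $r\le \sxc(P)$. After passing to a face of $\MS^r_+$ we may assume that $\mathcal L$ contains a positive definite matrix. By strong duality, $\ell_y(\pi(X))=\tr(XB_y)+c_y$ on $\mathcal L$, for some $B_y\succeq0$ and $c_y\ge0$. If $p_x=\pi(X_x)$ with $X_x\in\MS^r_+\cap\mathcal L$, then the matrices $X_x\oplus1$ and $B_y\oplus c_y$ give a factorization.
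\end{proof}

We also use a standard rescaling of factorizations.

\begin{lemma}\label{lem-scale}
A nonzero matrix $M$ with entries in $[0,1]$ has a factorization of size $r=\psdrank(M)$ with $\tr A(x)\le r$ and $B(y)\preceq I$ for all $x,y$.
\end{lemma}

\begin{proof}
By minimality of $r$, the matrix $\sum_xA(x)$ is positive definite. Let $A_*$ maximize the determinant over the convex hull of the matrices $A(x)$. After a congruence we may assume $A_*=I$. The first order optimality condition gives $\tr(A(x)-I)\le0$, and we have $\tr B(y)=\tr(A_*B(y))\le1$.
\end{proof}

For $1<p\le2$ and a random positive semidefinite matrix $Z$ taking finitely many values, set
\[
\Ent_p(Z)=\oE\tr Z^p-\tr(\oE Z)^p .
\]
The conditional version $\Ent_p(Z\mid X)$ is defined in the same way with conditional expectations. We need the case of two variables of the subadditivity theorem for matrix entropies.

\begin{theorem}[Chen and Tropp \cite{CT}]\label{theo-CT}
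If $Z$ is a function of two independent random variables $X_1,X_2$, then $\Ent_p(Z)\le\oE\Ent_p(Z\mid X_1)+\oE\Ent_p(Z\mid X_2)$.
\end{theorem}

Since $\oE\Ent_p(Z\mid X)=\Ent_p(Z)-\Ent_p(\oE[Z\mid X])$, this is the case $b=2$ of the inequality
\begin{equation}\label{eq-super}
\sum_{j=1}^b\Ent_p(\oE[Z\mid X_j])\le\Ent_p(Z)
\end{equation}
for a function $Z$ of independent variables $X_1,\dots,X_b$. The general case follows by induction, grouping $X_2,\dots,X_b$ into one variable.

Finally, a {\em pseudo-expectation of degree $4d$} on $\oF^N$ is a linear functional $L$ on the real functions of degree at most $4d$, such that $L(1)=1$ and $L(h^2)\ge0$ whenever $h$ has degree at most $2d$. Equivalently, there are unit vectors $g_u$ with
\begin{equation}\label{eq-gram}
L(\chi_{u+v})=\langle g_u,g_v\rangle\quad\text{for }|u|,|v|\le2d.
\end{equation}

\section{From pseudo-expectations to positive semidefinite rank}\label{sec-lift}

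In this section we bound the positive semidefinite rank of matrices with the pattern structure of \cite{Sherstov}, over an alphabet of any size $q=2^s$. Given an integer $b$, set
\[
X=(\oF^b)^N,\qquad Y=[b]^N\times\oF^N .
\]
So $x\in X$ consists of $N$ blocks $x_i\in\oF^b$. An element $y=(j,w)\in Y$ selects one entry in each block and shifts it, which gives
\[
x[y]:=(x_{i,j_i}+w_i)_{i\in[N]}\in\oF^N .
\]
With a matrix $M$ indexed by $X\times Y$ we associate the function
\[
h_M(z)=\oE\big[M(x,y)\ \big|\ x[y]=z\big]\qquad(z\in\oF^N).
\]
Under the condition $x[y]=z$, the element $y$ is still uniform, and the triples $(x_i,j_i,w_i)$ are independent, the law of the $i$th one depending only on $z_i$.

\begin{theorem}\label{theo-lift}
Let $1\le d\le N$ and assume
\begin{equation}\label{eq-b}
b\ge4\cdot10^4\,\big(2+\ln(qN/d)\big).
\end{equation}
Let $M$ be indexed by $X\times Y$ with entries in $[0,1]$. Assume that $h_M$ has degree at most $2d$ and that $L(h_M)\le-\delta<0$ for some pseudo-expectation $L$ of degree $4d$. Then $\psdrank(M)\ge\sqrt{\delta\,2^{d}}$.
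\end{theorem}

For the proof we fix
\[
\lambda=200,\qquad p'=2+\ln(qN/d),\qquad p=\frac{p'}{p'-1}\in(1,2].
\]
Then (\ref{eq-b}) reads $b\ge\lambda^2p/(p-1)$.

\subsection{Square roots with decaying Fourier coefficients}

For $z\in\oF^t$, let $\Phi_t(z)$ be the block column with blocks $\lambda^{-|u|/2}\chi_u(z)I$ for $u\in\oF^t$, where the order of $I$ is clear from the context. We first treat a single block. It is essential that the next inequality loses no constant factor, since it will be applied $N$ times.

\begin{lemma}\label{lem-one}
Let $A:\oF^b\to\MS^r_+$ and set $A_j(z)=\oE[A(x)\mid x_j=z]$ for $j\in[b]$ and $z\in\oF$. There are matrices $\Gamma_j\in\MS^{qr}_+$ such that
\[
A_j(z)=\Phi_1(z)^T\Gamma_j\Phi_1(z)\ \text{ for all } j,z,\qquad\text{and}\qquad\oE_j\tr\Gamma_j^p\le\oE_x\tr A(x)^p .
\]
\end{lemma}

\begin{proof}
Fix $j$ and expand $P(z):=A_j(z)^{1/2}=\sum_{u\in\oF}\chi_u(z)P_u$, where the matrices $P_u$ are symmetric. Let $U$ be the block row $(\lambda^{|u|/2}P_u)_{u\in\oF}$ and set $\Gamma_j=U^TU$. As $U\Phi_1(z)=P(z)$, the claimed identity holds.

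Set $\bar A=\oE_xA(x)=\sum_uP_u^2$ and $R=\sum_{u\ne0}P_u^2$. The matrix $\Gamma_j$ has the same nonzero eigenvalues as
\[
W:=UU^T=\bar A+(\lambda-1)R\ \preceq\ \lambda\bar A .
\]
The map $Z\mapsto\tr Z^p$ is convex and the map $Z\mapsto Z^{p-1}$ is operator monotone. Hence
\begin{equation}\label{eq-W}
\tr\Gamma_j^p-\tr\bar A^p\le p(\lambda-1)\tr(W^{p-1}R)\le p\lambda^2\tr(\bar A^{p-1}R).
\end{equation}
To bound the last trace we use that, for all scalars $a,t\ge0$,
\begin{equation}\label{eq-scalar}
(p-1)\,a^{p-1}(\sqrt t-\sqrt a)^2\le t^p-a^p-p\,a^{p-1}(t-a).
\end{equation}
Indeed, after expanding, (\ref{eq-scalar}) becomes $(2p-1)a^{p-1}t\le t^p+(2p-2)a^{p-1/2}t^{1/2}$, which is the weighted arithmetic-geometric mean inequality. Take orthonormal eigenbases of $\bar A$ and $A_j(z)$. Apply (\ref{eq-scalar}) to each eigenvalue $a$ of $\bar A$ and each eigenvalue $t$ of $A_j(z)$, multiply by the squared inner product of the two eigenvectors, and sum. This gives
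\[
(p-1)\tr\big(\bar A^{p-1}(P(z)-\bar A^{1/2})^2\big)\le\tr A_j(z)^p-\tr\bar A^p-p\tr\big(\bar A^{p-1}(A_j(z)-\bar A)\big).
\]
Now average over $z$. The last term vanishes, and $\oE_z(P(z)-\bar A^{1/2})^2=R+(P_0-\bar A^{1/2})^2\succeq R$. So we get $(p-1)\tr(\bar A^{p-1}R)\le\Ent_p(\oE[A\mid x_j])$. Combining with (\ref{eq-W}) and (\ref{eq-super}), we obtain
\[
\oE_j\tr\Gamma_j^p\le\tr\bar A^p+\frac{p\lambda^2}{(p-1)b}\Ent_p(A)\le\tr\bar A^p+\Ent_p(A)=\oE_x\tr A(x)^p. \qedhere
\]
\end{proof}

\begin{lemma}\label{lem-decay}
Let $A:X\to\MS^r_+$ satisfy $\tr A(x)\le r$ for all $x$. For $j\in[b]^N$ and $z\in\oF^N$ set $A_j(z)=\oE[A(x)\mid x_{i,j_i}=z_i\text{ for all }i]$. There are rectangular matrices $P_{j,u}$ $(u\in\oF^N)$ such that
\[
A_j(z)=\sum_{u,v}\chi_{u+v}(z)P_{j,u}^TP_{j,v}
\qquad\text{and}\qquad
\oE_j\sum_{|u|=t}\|P_{j,u}\|^2\le r^{3/2}\ee^{d/2}\Big(\frac{\ee}{\lambda}\Big)^t\ \text{ for all }t\ge0.
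\]
\end{lemma}

\begin{proof}
For $t=0,\dots,N$ we construct positive semidefinite matrices $\Gamma^{(t)}$, depending on $j_1,\dots,j_t$ and on $x_{t+1},\dots,x_N$, such that $\oE\tr(\Gamma^{(t)})^p\le\oE\tr A^p$ and
\[
\oE\big[A(x)\ \big|\ x_{i,j_i}=z_i\ (i\le t),\ x_{t+1},\dots,x_N\big]=\Phi_t(z)^T\,\Gamma^{(t)}\,\Phi_t(z)\quad\text{for all }z\in\oF^t.
\]
Start with $\Gamma^{(0)}=A$. To get $\Gamma^{(t+1)}$, apply Lemma \ref{lem-one} to the function $x_{t+1}\mapsto\Gamma^{(t)}$, for each value of the other arguments. The identity is preserved since $\Phi_t(z)$ does not depend on $x_{t+1}$. At the end we have matrices $\Gamma_j\succeq0$ with $A_j(z)=\Phi_N(z)^T\Gamma_j\Phi_N(z)$ and $\oE_j\tr\Gamma_j^p\le r^p$.

Write $\Gamma_j=U^TU$ and define the $P_{j,u}$ by $U=(\lambda^{|u|/2}P_{j,u})_{u}$. This gives the first claim. Let $n_t$ be the number of $u\in\oF^N$ with $|u|=t$. Then $\lambda^t\sum_{|u|=t}\|P_{j,u}\|^2$ is the inner product of $\Gamma_j$ with an orthogonal projector of rank $rn_t$. By H\"older's inequality it is at most $(rn_t)^{1/p'}(\tr\Gamma_j^p)^{1/p}$, so its mean is at most $r^{3/2}n_t^{1/p'}$. Finally,
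\[
\sum_tn_t\Big(\frac{d}{qN}\Big)^t\le\Big(1+\frac dN\Big)^N\le\ee^d .
\]
Hence $n_t\le\ee^d(qN/d)^t$ and $n_t^{1/p'}\le\ee^{d/2+t}$, which gives the second claim.
\end{proof}

\subsection{Truncating a pseudo-expectation}

The functions in Lemma \ref{lem-decay} do not have low degree, so $L$ cannot be applied to them. We use instead the functional $L_0$ given by $L_0(\chi_u)=L(\chi_u)$ if $|u|\le2d$ and $L_0(\chi_u)=0$ otherwise. It need not be nonnegative on squares, but it admits the following bound, which involves neither $q$ nor $N$.

\begin{lemma}\label{lem-trunc}
Given $t,t'\ge0$, there are vectors $a_u$ $(|u|=t)$ and $a'_v$ $(|v|=t')$ such that
\[
L_0(\chi_{u+v})=\langle a_u,a'_v\rangle,\qquad\|a_u\|^2\le5^t,\qquad\|a'_v\|^2\le5^{t'}.
\]
\end{lemma}

\begin{proof}
For $|u|=t$ and $|v|=t'$ we have the polynomial identity
\begin{equation}\label{eq-gen}
\sigma^{|u+v|}=\sum_{(O,R)}\sigma^{\,t+t'-|O|-2|R|}(1-\sigma)^{|O|+|R|},
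\end{equation}
where the sum is over the pairs of disjoint sets $O,R\subseteq\supp(u)\cap\supp(v)$ such that $u$ and $v$ agree on $R$. Indeed, both sides factor over the coordinates. A coordinate with $0\ne u_i\ne v_i\ne0$ contributes $\sigma^2+\sigma(1-\sigma)=\sigma$ to the right hand side, one with $u_i=v_i\ne0$ contributes $\sigma^2+\sigma(1-\sigma)+(1-\sigma)=1$, and the other cases are clear.

For disjoint sets $O,R$ with $|O|+|R|\le\min(t,t')$, let $c(O,R)$ be the sum of the coefficients of $\sigma^0,\dots,\sigma^{2d}$ in the summand of (\ref{eq-gen}). For all other pairs set $c(O,R)=0$. Then $|c(O,R)|\le2^{|O|+|R|}$. If $c(O,R)\ne0$, then $t+t'-|O|-2|R|\le2d$, and thus $t-|R|\le2d$ and $t'-|R|\le2d$.

Let $u|_R$ be the restriction of $u$ to $R$, and let $u^R$ be obtained from $u$ by setting the coordinates in $R$ to zero. Take orthonormal vectors $f_{O,R,\xi}$ $(\xi\in\oF^R)$ and the vectors $g_u$ from (\ref{eq-gram}), and define
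\[
a_u=\sum_{(O,R)}\frac{c(O,R)}{|c(O,R)|^{1/2}}\ f_{O,R,u|_R}\otimes g_{u^R},\qquad
a'_v=\sum_{(O,R)}|c(O,R)|^{1/2}\ f_{O,R,v|_R}\otimes g_{v^R}.
\]
Here the sums are over the disjoint subsets $O,R$ of $\supp(u)$, respectively $\supp(v)$, with $c(O,R)\neq0$. We have $\|a_u\|^2\le\sum_{(O,R)}2^{|O|+|R|}\le5^t$, and likewise for $a'_v$. If $u|_R=v|_R$ then $u^R+v^R=u+v$. So $\langle a_u,a'_v\rangle$ is the sum of $c(O,R)L(\chi_{u+v})$ over the pairs in (\ref{eq-gen}) with $c(O,R)\ne0$. By (\ref{eq-gen}) these coefficients add up to $1$ if $|u+v|\le2d$ and to $0$ otherwise.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo-lift}]
Take a factorization of $M$ of size $r$ as in Lemma \ref{lem-scale} and apply Lemma \ref{lem-decay}. We get
\[
h_M(z)=\oE_{j,w}\tr\big(A_j(z+w)B(j,w)\big)=\sum_{u,v}C_{uv}\,\chi_{u+v}(z),
\]
where
\[
C_{uv}=\oE_{j,w}\big\langle\chi_u(w)P_{j,u}B(j,w)^{1/2},\ \chi_v(w)P_{j,v}B(j,w)^{1/2}\big\rangle .
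\]
As $h_M$ has degree at most $2d$, we have
\[
L(h_M)=L_0(h_M)=\sum_{t,t'}D_{t,t'},\qquad\text{where}\quad D_{t,t'}=\sum_{|u|=t,\ |v|=t'}C_{uv}L_0(\chi_{u+v}).
\]
The terms with $t,t'\le d$ add up to the inner product of the positive semidefinite matrices $(C_{uv})$ and $(L(\chi_{u+v}))$, indexed by $|u|,|v|\le d$. So their sum is nonnegative.

For any other pair $t,t'$ we use the vectors of Lemma \ref{lem-trunc} and set
\[
\Psi=\sum_{|u|=t}\chi_u(w)\,a_u\otimes P_{j,u},\qquad\Psi'=\sum_{|v|=t'}\chi_v(w)\,a'_v\otimes P_{j,v}.
\]
Then $D_{t,t'}=\oE_{j,w}\langle\Psi B^{1/2},\Psi'B^{1/2}\rangle$. Since $B\preceq I$, this gives $D_{t,t'}^2\le\oE\|\Psi\|^2\cdot\oE\|\Psi'\|^2$. By orthogonality of the characters, $\oE_w\|\Psi\|^2\le5^t\sum_{|u|=t}\|P_{j,u}\|^2$. So Lemma \ref{lem-decay} yields
\[
|D_{t,t'}|\le r^{3/2}\ee^{d/2}\tau^{t+t'},\qquad\text{where }\tau=\sqrt{5\ee/\lambda}<0.261.
\]
As $2\tau\le(1-\tau)^2$ and $\tau\sqrt\ee\le1/2$, we conclude that
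\[
\delta\le\sum_{\max(t,t')>d}|D_{t,t'}|\le r^{3/2}\ee^{d/2}\frac{2\tau^{d+1}}{(1-\tau)^2}\le r^2\,2^{-d}. \qedhere
\]
\end{proof}

\section{A random system of linear constraints}\label{sec-system}

In this section we prepare the common input of our two constructions. It is a system of linear constraints that is far from satisfiable, but is satisfied by a pseudo-expectation of linear degree. The method is due to Grigoriev \cite{Grigoriev} and Schoenebeck \cite{Schoenebeck}, and its version for codes to \cite{Tulsiani,BCGVZ}. We give the proof because we need to know how the degree depends on $q$.

\subsection{The system}

A {\em constraint} $C$ of arity $\kappa$ consists of an ordered tuple of $\kappa$ distinct variables $i\in[N]$ and a nonempty affine subspace $\Lambda_C\subseteq\oF^\kappa$. We write $z_C$ for the restriction of $z\in\oF^N$ to these variables, and $z$ {\em satisfies} $C$ if $z_C\in\Lambda_C$.

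\begin{proposition}\label{prop-system}
Let $6\le\kappa\le q=2^s$, $\gamma=q^{-3\kappa}$, $N\ge16/\gamma$ and $d=\lfloor\gamma N/8\rfloor$. There exist a list of $q^{\kappa+2}N$ constraints of arity $\kappa$ and a pseudo-expectation $L$ of degree $4d$ with the following properties.
\begin{description}
\item[(i)] Every $z\in\oF^N$ satisfies at most a fraction $2q^{4-\kappa}$ of the constraints.
\item[(ii)] For every $z\in\oF^N$, the fraction of constraints $C$ such that $z_C$ agrees with some element of $\Lambda_C$ in at least $6$ positions is at most $2\binom\kappa6q^{-2}$.
\item[(iii)] Let $\mathcal T$ be a set of at most $2d/\kappa$ constraints. If a function $h$ depends only on the variables of $\mathcal T$ and vanishes whenever all constraints of $\mathcal T$ are satisfied, then $L(h)=0$.
\end{description}
\end{proposition}

\begin{proof}
Let $\Lambda\subseteq\oF^\kappa$ consist of the evaluations of the polynomials of degree at most $3$ at $\kappa$ distinct points. Then $|\Lambda|=q^4$, and every nonzero vector of $\Lambda^\perp$ has at least $5$ nonzero entries. We choose the constraints independently, each with a uniform tuple of variables and with $\Lambda_C=a_C+\Lambda$ for a uniform $a_C\in\oF^\kappa$.

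Fix $z$ and $t\in\{6,\kappa\}$. The probability that $z_C$ agrees with an element of $\Lambda_C$ in at least $t$ positions is at most $\pi_t=\binom\kappa tq^{4-t}$. By the Chernoff bound, the fraction of such constraints exceeds $2\pi_t$ with probability at most $\exp(-\pi_tq^{\kappa+2}N/3)\le\exp(-q^2N/3)$. Taking a union bound over $z$ and $t$, we see that (i) and (ii) hold with probability more than $1/2$.

Next we consider the following expansion property: any $t\le\gamma N$ constraints involve at least $(\kappa-2)t$ variables. If we reveal the $\kappa t$ variables of $t$ given constraints one at a time, then each is a repetition with conditional probability at most $\kappa t/N$. So the property fails with probability at most
\[
\sum_{1\le t\le\gamma N}\Big(\frac{\ee q^{\kappa+2}N}{t}\Big)^t2^{\kappa t}\Big(\frac{\kappa t}{N}\Big)^{2t}\le\sum_{t\ge1}\big(\ee q^{\kappa+2}2^\kappa\kappa^2\gamma\big)^t\le\sum_{t\ge1}4^{-t}=\frac13 .
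\]
We fix a system satisfying (i), (ii) and the expansion property, and we construct $L$.

A {\em derivation} is a family $\theta=(\theta_C)$ of vectors in $\Lambda^\perp$, one for each constraint. Its {\em size} is the number of nonzero $\theta_C$. Let $u(\theta)\in\oF^N$ be the sum of the vectors $\theta_C$, each placed on the variables of $C$, and set $\sg(\theta)=\prod_C\chi_{\theta_C}(a_C)$. By expansion, among the $\kappa t$ positions of $t\le\gamma N$ constraints, at most $4t$ carry a variable that occurs more than once. Hence
\begin{equation}\label{eq-size}
|u(\theta)|\ge5t-4t=t\quad\text{if $\theta$ has size } t\le\gamma N .
\end{equation}
Call $\theta$ {\em short} if its size is at most $\gamma N/2$, and call $u$ {\em derivable} if $u=u(\theta)$ for a short $\theta$. This $\theta$ is unique, by (\ref{eq-size}) applied to the sum of two candidates. For $|u|\le4d$ we set $L(\chi_u)=\sg(\theta)$ in this case, and $L(\chi_u)=0$ if $u$ is not derivable. Then $L(1)=1$, and we claim that
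\begin{equation}\label{eq-mult}
L(\chi_{u+v})=L(\chi_u)L(\chi_v)\quad\text{if $v$ is derivable and }|u|,|v|,|u+v|\le4d .
\end{equation}
Indeed, if $u$ is derivable, then the sum of the two short derivations has size at most $\gamma N$. By (\ref{eq-size}) its size is at most $4d\le\gamma N/2$, so it is short and (\ref{eq-mult}) holds. If $u$ is not derivable, then by the same argument $u+v$ is not derivable either.

It follows that derivability of $u+v$ is an equivalence relation on $\{u:|u|\le2d\}$. The matrix $(L(\chi_{u+v}))$ is block-diagonal with respect to its classes, and on the class of $u_0$ its entries are $L(\chi_{u+u_0})L(\chi_{v+u_0})$. So it is positive semidefinite and $L$ is a pseudo-expectation.

Finally, let $\mathcal T$ and $h$ be as in (iii), and let $1_{\mathcal T}$ be the indicator function of the points satisfying all constraints of $\mathcal T$. Then $1_{\mathcal T}$ is the mean of $\sg(\theta)\chi_{u(\theta)}$ over the derivations $\theta$ supported in $\mathcal T$, which are all short. By (\ref{eq-mult}) we get $L(h)=L(h1_{\mathcal T})=L(0)=0$.
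\end{proof}

From now on we set
\begin{equation}\label{eq-bchoice}
b=10^6\kappa s=10^6\kappa\log_2q .
\end{equation}
Since $N/d\le16q^{3\kappa}$, condition (\ref{eq-b}) holds. Note that $b$ does not depend on $N$.

\subsection{Amplification and choice of parameters}

We amplify the gap by the randomized product of Berman and Schnitger \cite{BS}.

\begin{lemma}\label{lem-sample}
Let $k,\ell,T\ge1$ be integers and $m=kT^\ell$. Let $\mathcal F$ be a family of at most $2^{k\ell}$ events in a finite probability space $\Omega$, each of probability at most $1/(6T)$. Then there are $\omega^1,\dots,\omega^m\in\Omega^\ell$ such that, for every $\mathcal E\in\mathcal F$, fewer than $k$ indices $a\in[m]$ satisfy $\omega^a\in\mathcal E^\ell$.
\end{lemma}

\begin{proof}
If all entries of all tuples are drawn independently, then the probability of failure is at most $2^{k\ell}(\ee m/k)^k(6T)^{-k\ell}=(\ee\,3^{-\ell})^k<1$.
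\end{proof}

In each of the next two sections we fix $\kappa$ and $q$, integers $f\ge1$ and $T,Q,H\ge2$, and an exponent $0<\beta<\log T/\log(TQ)$, all depending only on $\varepsilon$. Given $n$ and $k$ we then set
\begin{equation}\label{eq-param}
\ell=\Big\lfloor\frac{\log(n/k)}{\log(TQ)}\Big\rfloor,\qquad m=kT^\ell,\qquad N=\Big\lfloor\frac{k\ell}{H}\Big\rfloor,\qquad d=\Big\lfloor\frac{\gamma N}{8}\Big\rfloor ,
\end{equation}
so that $mQ^\ell\le n$ and $2^{HN}\le2^{k\ell}$.

\begin{lemma}\label{lem-param}
There are $c>0$ and $k_0\ge2$, depending only on the fixed constants, such that for $k_0\le k\le n/k_0$ we have $N\ge16/\gamma$ and
\[
d\ge f\kappa\ell,\qquad m>2k(n/k)^\beta,\qquad 2^{d/2}/m>(n/k)^{ck}+2 .
\]
\end{lemma}

\begin{proof}
For large $k_0$ we have $\ell\ge1$, so that $\ell\ge\log(n/k)/(2\log(TQ))$, and we have $N\ge16/\gamma$ and $d\ge\gamma k\ell/(32H)$. The first inequality follows by increasing $k_0$. So does the second one, since $T^\ell\ge T^{-1}(n/k)^{\log T/\log(TQ)}$. For large $k_0$ we also have $\log_2m=\log_2k+\ell\log_2T\le d/4$, and thus $2^{d/2}/m\ge2^{d/4}>2^{d/8}+2$. Finally, $2^{d/8}\ge(n/k)^{ck}$ if $c$ is small enough.
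\end{proof}

\section{On the size of relaxations of the stable set polytope}\label{sec-stab}

In this section we answer Question \ref{q2}.

\subsection{Upper bound on the ratio}

The following construction extends the case $k=1$, which is due to \cite{FJ,Bazzi}.

\begin{proposition}\label{prop-upper}
Let $G$ be a graph on $n$ nodes and $1\le k\le n$. There is a polytope $P$, having a linear extended formulation with at most $2n+(\ee n/k)^k$ inequalities, such that
\[
\STAB(G)\subseteq P\subseteq2\big\lceil\sqrt{n/k}\,\big\rceil\cdot\STAB(G).
\]
\end{proposition}

\begin{proof}
Set $g=\lceil\sqrt{n/k}\rceil$. As long as possible, delete a stable set with more than $gk$ nodes. At most $n/(gk)\le g$ sets are deleted, and the set $R$ of remaining nodes satisfies $\alpha(G[R])\le gk$. Let $P_R\subseteq\oR^R$ be the convex hull of the incidence vectors of the stable subsets of $R$ with at most $k$ nodes. It has at most $(\ee n/k)^k$ vertices, so $P=[0,1]^{V\setminus R}\times gP_R$ has a formulation of the claimed size. Every stable subset of $R$ splits into $g$ sets with at most $k$ nodes, and thus $\STAB(G)\subseteq P$. Each of the two factors of $P$, extended by zeros, is contained in $g\cdot\STAB(G)$, which gives the other inclusion.
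\end{proof}

\subsection{Lower bound on the ratio}

We now show that semidefinite relaxations cannot improve the exponent $1/2$, even for $0/1$ weights.

\begin{theorem}\label{theo-stab}
For every $0<\varepsilon<1/2$ there are $c>0$ and $k_0$ such that, for all integers $n,k$ with $k_0\le k\le n/k_0$, there is a graph $G=(V,E)$ on $n$ nodes with the following property. For every convex set $P\supseteq\STAB(G)$ with $\sxc(P)\le(n/k)^{ck}$ there is a set $W\subseteq V$ such that
\[
\alpha(G[W])\le k\qquad\text{and}\qquad\sup_{p\in P}\ \mathbf 1_W^Tp>k\,(n/k)^{1/2-\varepsilon}.
\]
\end{theorem}

\begin{proof}
Set $\beta=1/2-\varepsilon$ and choose $\kappa\ge6$ with $(\kappa-5)/(2\kappa-4)>\beta$. Next choose $q=2^s\ge\max(\kappa,16)$ so large that $b^\kappa\le q$. This is possible because $b$ is logarithmic in $q$, by (\ref{eq-bchoice}). Set
\[
f=1,\qquad T=q^{\kappa-5},\qquad Q=q^{\kappa+1},\qquad H=s .
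\]
We use the parameters (\ref{eq-param}), the constants of Lemma \ref{lem-param} and the system of Proposition \ref{prop-system}.

Let $\Omega$ be the set of constraints, with the uniform distribution. Each of the $2^{HN}$ points $z\in\oF^N$ defines the event consisting of the constraints that it satisfies. This event has probability at most $2q^{4-\kappa}\le1/(6T)$. So Lemma \ref{lem-sample} gives $\ell$-tuples of constraints $\omega^1,\dots,\omega^m$ such that
\begin{equation}\label{eq-few}
\sum_{a=1}^m1_a(z)<k\quad\text{for all }z\in\oF^N,
\end{equation}
where $1_a(z)\in\{0,1\}$ indicates whether $z$ satisfies all constraints in $\omega^a$. Let $N_a\subseteq[N]$ be the set of variables of these constraints, so that $|N_a|\le\kappa\ell$.

The nodes of $G$ are the triples $(a,j,\xi)$ with $a\in[m]$, $j\in[b]^{N_a}$ and $\xi\in\oF^{N_a}$. We view such a node as the partial assignment $x_{i,j_i}=\xi_i$ $(i\in N_a)$ to the entries of $x\in X$. Two nodes are adjacent if they assign different values to the same entry. There are at most $m(bq)^{\kappa\ell}\le mQ^\ell\le n$ nodes, and we add isolated nodes to have exactly $n$.

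For $x\in X$, the triples that agree with $x$ form a stable set $S_x$. For $y=(j,w)\in Y$, let $W_y$ consist of the triples $(a,j|_{N_a},\xi)$ such that $\xi+w|_{N_a}$ satisfies all constraints in $\omega^a$. The nodes of a stable subset of $W_y$ have distinct indices $a$, and their vectors $\xi$ are restrictions of a common vector $\bar\xi\in\oF^N$. Applying (\ref{eq-few}) to $z=\bar\xi+w$ we get $\alpha(G[W_y])<k$. Moreover, by construction,
\[
|S_x\cap W_y|=\sum_{a=1}^m1_a(x[y]).
\]

Assume now that $P\supseteq \STAB(G)$ is convex and that no set $W$ is as in the statement. As $m>2k(n/k)^\beta$, the affine functions $1-\frac2m\mathbf 1_{W_y}^Tp$ are nonnegative on $P$. By Lemma \ref{lem-fact}, the matrix
\[
M(x,y)=1-\frac2m\,|S_x\cap W_y|,
\]
whose entries lie in $[0,1]$, satisfies $\psdrank(M)\le\sxc(P)+1$. The function $h_M=1-\frac2m\sum_a1_a$ has degree at most $\kappa\ell\le2d$. Proposition \ref{prop-system}(iii) gives $L(1-1_a)=0$ for all $a$, and thus $L(h_M)=-1$. By Theorem \ref{theo-lift} and Lemma \ref{lem-param} we obtain $\sxc(P)\ge2^{d/2}-1>(n/k)^{ck}$.
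\end{proof}

\section{On the size of inner approximations of the copositive cone}\label{sec-cop}

In this section we answer Question \ref{q1} and derive the consequences announced in the introduction.

\begin{theorem}\label{theo-cop}
For every $0<\varepsilon<1$ there are $c>0$ and $k_0$ such that the following holds for all integers $n,k$ with $k_0\le k\le n/k_0$. For every convex cone $\MK\subseteq\COP_n$ with $\sxc(\MK)\le(n/k)^{ck}$ there is a graph $G$ on $n$ nodes such that
\[
\alpha(G)\le k\qquad\text{and}\qquad\vartheta_\MK(G)>k\,(n/k)^{1-\varepsilon}.
\]
\end{theorem}

In Section \ref{sec-stab} a node had to record a value for every variable in its constraints. This forced $Q>T$ and limited the exponent to $1/2$. Now the edges may depend on $y$. We use this freedom to let a node record only $2f$ bits per test, while a test is passed with probability about $2^{-f^2}$.

Set $\beta=1-\varepsilon$ and choose $f\ge3$ with $(f^2-4)/(f^2+2f-4)>\beta$. Set $\kappa=6\cdot4^{f^2}$, choose $q=2^s\ge\kappa^4$, and set
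\[
T=2^{f^2-4},\qquad Q=2^{2f},\qquad H=q^b+q^{\kappa+2}q^{b\kappa}.
\]
We again use the parameters (\ref{eq-param}), the constants of Lemma \ref{lem-param} and the system of Proposition \ref{prop-system}.

\subsection{A test with short answers}

For a constraint $C$, the restriction $x_C$ of $x\in X$ to the blocks of $C$ lies in $(\oF^b)^\kappa$. For $y\in Y$ the vector $x[y]_C$ is a surjective affine function of $x_C$. So there is a nonempty affine subspace $\Lambda^y_C\subseteq(\oF^b)^\kappa$ such that
\[
x[y]\text{ satisfies }C\iff x_C\in\Lambda_C^y .
\]
It depends only on the pairs $(j_i,w_i)$ with $i$ in $C$. Let $D^y_C$ be the additive group of all $v\in(\oF^b)^\kappa$ for which $\chi_v$ is constant on $\Lambda^y_C$.

A {\em table} $F$ consists of functions $F_i:\oF^b\to\{\pm1\}$ for the variables $i$ and $F_C:(\oF^b)^\kappa\to\{\pm1\}$ for the constraints $C$. There are $2^{HN}$ tables. We call $F$ {\em $y$-folded} if, for all $C$ and $v$,
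\begin{equation}\label{eq-fold}
F_C(v+v')=F_C(v)\,\chi_{v'}(\xi)\quad\text{whenever }v'\in D^y_C\text{ and }\xi\in\Lambda^y_C .
\end{equation}
In that case $\widehat{F_C}$ is supported in $\Lambda^y_C$. Indeed, if $\xi'\notin\Lambda^y_C$, then some $v'\in D^y_C$ satisfies $\chi_{v'}(\xi')=-\chi_{v'}(\xi)$ for $\xi\in\Lambda^y_C$, and translating the argument of $F_C$ by $v'$ gives $\widehat{F_C}(\xi')=-\widehat{F_C}(\xi')$.

A random {\em test} is drawn as follows. Choose a variable $i$ with probability proportional to the number of constraints containing it. Then choose, independently and uniformly, constraints $C_1,\dots,C_f$ containing $i$, vectors $u_1,\dots,u_f\in\oF^b$ and vectors $v_1,\dots,v_f\in(\oF^b)^\kappa$. Let $\Omega$ be the resulting probability space. For $u\in\oF^b$, let $u^C\in(\oF^b)^\kappa$ have the block $u$ at the position of $i$ in $C$ and zeros elsewhere. The table $F$ {\em passes} the test if
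\begin{equation}\label{eq-test}
F_{C_\nu}\big(v_\nu+u_\mu^{C_\nu}\big)=F_{C_\nu}(v_\nu)\,F_i(u_\mu)\quad\text{for all }\mu,\nu\in[f].
\end{equation}
Note that neither $\Omega$ nor (\ref{eq-test}) involves $y$. This is the graph test of Samorodnitsky and Trevisan \cite{ST}, applied to folded Hadamard codes as in \cite{Khot}. Its analysis follows H\aa stad and Wigderson \cite{HW}.

\begin{lemma}\label{lem-test}
A table that is $y$-folded for some $y\in Y$ passes with probability at most $2^{1-f^2}$.
\end{lemma}

\begin{proof}
The probability of passing equals $2^{-f^2}\sum_{\mathcal A\subseteq[f]^2}E_{\mathcal A}$, where
\[
E_{\mathcal A}=\oE\prod_{(\mu,\nu)\in\mathcal A}F_{C_\nu}\big(v_\nu+u_\mu^{C_\nu}\big)F_{C_\nu}(v_\nu)F_i(u_\mu)
\]
and the expectation is over $\Omega$. As $E_\emptyset=1$, it suffices to show that $E_{\mathcal A}\le2^{-f^2}$ if $\mathcal A\ne\emptyset$. By symmetry we may assume $(1,1)\in\mathcal A$, and we write $C,u,v$ for $C_1,u_1,v_1$. Given $i$, the remaining choices are independent of $(C,u,v)$. For each $i$ we fix them so as to maximize the conditional expectation. The product then takes the form $F_C(v+u^C)\varphi_i(u)\psi_{i,C}(v)$, where $\varphi_i$ and $\psi_{i,C}$ have values $\pm1$ and $\varphi_i$ does not depend on $C$. Using the Cauchy--Schwarz inequality and Parseval's identity we get
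\[
E_{\mathcal A}\le\oE_{i,C}\sum_\xi\widehat{F_C}(\xi)\,\widehat{\varphi_i}(\xi_i)\,\widehat{\psi_{i,C}}(\xi)\le\sqrt\pi,\qquad\text{where}\quad\pi:=\oE_{i,C}\sum_\xi\widehat{F_C}(\xi)^2\,\widehat{\varphi_i}(\xi_i)^2 .
\]
Here $\xi_i$ is the block of $\xi$ at the position of $i$. The pair $(i,C)$ is distributed as a uniform constraint together with a uniform variable in it.

Draw, independently, a block $x_i$ with law $\widehat{\varphi_i}^{\,2}$ for each $i$ (with $x_i=0$ if $i$ is in no constraint) and a vector $\xi^C\in\Lambda^y_C$ with law $\widehat{F_C}^{\,2}$ for each $C$. Then $\pi$ is the expected fraction of pairs $(i,C)$ with $\xi^C_i=x_i$. If $\xi^C$ and $x_C$ have $6$ blocks in common, then $x[y]_C$ agrees with an element of $\Lambda_C$ in $6$ positions. So Proposition \ref{prop-system}(ii) gives
\[
\pi\le\frac5\kappa+2\binom\kappa6q^{-2}\le\frac6\kappa=4^{-f^2}. \qedhere
\]
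\end{proof}

Since $2^{1-f^2}\le1/(6T)$ and there are at most $2^{k\ell}$ tables, Lemma \ref{lem-sample} provides $\ell$-tuples of tests $\omega^1,\dots,\omega^m$ such that, for every $y\in Y$,
\begin{equation}\label{eq-fewtests}
\text{each $y$-folded table passes all tests of $\omega^a$ for fewer than $k$ indices $a$.}
\end{equation}

\subsection{Constructing the graphs}

An {\em answer} to a test is a vector $(\sigma,\tau)\in\{\pm1\}^f\times\{\pm1\}^f$. It makes the following {\em claims} about the values of a table:
\[
(i,u_\mu,\sigma_\mu),\qquad(C_\nu,v_\nu,\tau_\nu),\qquad\big(C_\nu,\ v_\nu+u_\mu^{C_\nu},\ \sigma_\mu\tau_\nu\big)\qquad(\mu,\nu\in[f]).
\]
A table with all these values passes the test. Given $y\in Y$, we say that two claims are in {\em conflict} if they are of the form $(i,u,1)$ and $(i,u,-1)$, or if they are of the form $(C,v,\eta)$ and $(C,v',\eta')$ with $\chi_{v+v'}(\xi)=-\eta\eta'$ for all $\xi\in\Lambda^y_C$.

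We now define a graph $G_y$, whose node set does not depend on $y$. A node consists of an index $a\in[m]$ and an answer to each of the $\ell$ tests in $\omega^a$. Two distinct nodes are adjacent if they have the same index, or if the union of their sets of claims contains a conflict. There are $mQ^\ell\le n$ such nodes. To have exactly $n$ we add nodes that are adjacent to all others.

For $x\in X$, the {\em true answer} to a test is given by $\sigma_\mu=\chi_{u_\mu}(x_i)$ and $\tau_\nu=\chi_{v_\nu}(x_{C_\nu})$. Let $S_x$ be the set of the $m$ nodes, one for each index, in which all answers are true. This set does not depend on $y$ either.

\begin{lemma}\label{lem-alpha}
We have $\alpha(G_y)\le k$ for all $y\in Y$.
\end{lemma}

\begin{proof}
Let $S$ be a stable set with $|S|\ge2$. It contains none of the added nodes, its nodes have distinct indices, and no two of its claims are in conflict. By (\ref{eq-fewtests}) it suffices to find a $y$-folded table with all the claimed values. The functions $F_i$ can clearly be chosen in this way. We define $F_C$ on each coset of $D^y_C$ separately. If there is a claim $(C,v,\eta)$ with $v$ in the coset, then we pick one and set $F_C(v)=\eta$. Otherwise we set $F_C(v)=1$ for some $v$ in the coset. Then we extend $F_C$ to the coset by (\ref{eq-fold}). Consider another claim $(C,v+v',\eta')$ with $v'\in D^y_C$. As there is no conflict, the constant value of $\chi_{v'}$ on $\Lambda^y_C$ is $\eta\eta'$, and thus $F_C(v+v')=\eta'$.
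\end{proof}

As $|S_x|=m>k$, the set $S_x$ contains an edge of $G_y$. The next result shows that even this weak inequality has no small semidefinite factorization.

\begin{proposition}\label{prop-edges}
The matrix $\big(e_{G_y}(S_x)-1\big)_{x\in X,\,y\in Y}$ has positive semidefinite rank larger than $(n/k)^{ck}+2$.
\end{proposition}

\begin{proof}
Set $M(x,y)=(e_{G_y}(S_x)-1)/m^2\in[0,1]$. For $a<a'$, let $M_{aa'}(x,y)\in\{0,1\}$ indicate whether the nodes of $S_x$ with indices $a,a'$ are adjacent in $G_y$. Let $\mathcal T$ be the set of constraints that occur in the tests of $\omega^a$ and $\omega^{a'}$, so that $|\mathcal T|\le2f\ell\le2d/\kappa$.

The entry $M_{aa'}(x,y)$ depends only on the triples $(x_i,j_i,w_i)$ for the variables $i$ of $\mathcal T$. Hence $h_{M_{aa'}}$ depends only on these variables, and it has degree at most $2d$. All claims of the two nodes are of the form $(i,u,\chi_u(x_i))$ or $(C,v,\chi_v(x_C))$ with $C\in\mathcal T$. If $x[y]$ satisfies all constraints of $\mathcal T$, then $x_C\in\Lambda^y_C$ for $C\in\mathcal T$, so there is no conflict and $M_{aa'}(x,y)=0$. By Proposition \ref{prop-system}(iii) we get $L(h_{M_{aa'}})=0$.

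Summing over $a<a'$, we find that $h_M$ has degree at most $2d$ and $L(h_M)=-1/m^2$. Theorem \ref{theo-lift} gives $\psdrank(M)\ge2^{d/2}/m$, and we conclude with Lemma \ref{lem-param}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo-cop}]
Assume that $\vartheta_\MK(G)\le k(n/k)^{\beta}$ for all graphs on $[n]$ with $\alpha(G)\le k$. By Lemmas \ref{lem-alpha} and \ref{lem-param}, for each $y\in Y$ there is $t_y\le m/2$ such that $t_y(I+A_{G_y})-J\in\MK$, and $t_y>0$ by (\ref{eq-cop}). Since $\MK\subseteq\COP_n$, the linear functions $Z\mapsto\mathbf 1_{S_x}^TZ\,\mathbf 1_{S_x}$ are nonnegative on $\MK$. By Lemma \ref{lem-fact}, the matrix with entries
\[
\frac1{2t_y}\,\mathbf 1_{S_x}^T\big(t_y(I+A_{G_y})-J\big)\mathbf 1_{S_x}=e_{G_y}(S_x)-\theta_y,\qquad\text{where }\ \theta_y=\frac12\Big(\frac{m^2}{t_y}-m\Big)\ge\frac m2\ge1,
\]
has positive semidefinite rank at most $\sxc(\MK)+1$. Adding $\theta_y-1$ to column $y$ gives the matrix of Proposition \ref{prop-edges}. Therefore $\sxc(\MK)>(n/k)^{ck}$.
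\end{proof}

\begin{remark}\label{rem-cor}
In the setting of \cite{BFPS,BM} one takes a convex set $P\supseteq\{zz^T:z\in\{0,1\}^n\}$ and bounds $\alpha(G)$ by $\sup_{Z\in P}\langle I-A_G,Z\rangle$. Theorem \ref{theo-cop} also holds for these bounds. Indeed, if they are at most $m/2$ for all graphs $G_y$, then Lemma \ref{lem-fact} applies to the matrix with entries $2(e_{G_y}(S_x)-m/4)$, and we conclude in the same way since $m\ge4$.
\end{remark}

\subsection{The trade-off between size and accuracy}

Let $s_{\rm cop}(n,\rho)$ be the least value of $\ln\sxc(\MK)$ over the convex cones $\MK\subseteq\COP_n$ that satisfy $\vartheta_\MK(G)\le\rho\,\alpha(G)$ for all graphs on $[n]$. Let $s_{\rm stab}(n,\rho)$ be the maximum, over these graphs, of the least value of $\ln\sxc(P)$ with $\STAB(G)\subseteq P\subseteq\rho\cdot\STAB(G)$.

\begin{coro}\label{cor-ratio}
For every $0<\varepsilon<1/2$ there are $c_1,c_2>0$ such that the following holds for all large $n$.
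\begin{description}
\item[(i)] If $1\le\rho\le n^{1-\varepsilon}$, then $\ c_1\,n/\rho^{1+\varepsilon}\le s_{\rm cop}(n,\rho)\le c_2\,n\ln(2\rho)/\rho$.
\item[(ii)] If $1\le\rho\le n^{1/2-\varepsilon}$, then $\ c_1\,n/\rho^{2+\varepsilon}\le s_{\rm stab}(n,\rho)\le c_2\,n\ln(2\rho)/\rho^2$.
\end{description}
\end{coro}

\begin{proof}
For the lower bound in (i), apply Theorem \ref{theo-cop} with exponent $1/(1+\varepsilon)$ in place of $1-\varepsilon$, and with $k=\lfloor n/(k_0\rho^{1+\varepsilon})\rfloor$. Then $k_0\le k\le n/k_0$ for large $n$, and $(n/k)^{1/(1+\varepsilon)}\ge\rho$. For the lower bound in (ii), apply Theorem \ref{theo-stab} in the same way, with exponent $1/(2+\varepsilon)$ and $k=\lfloor n/(k_0\rho^{2+\varepsilon})\rfloor$.

For the upper bound in (i), take $\MK=\MK_n^{(k-1)}$ with $k=\lceil n/\rho\rceil$ and use (\ref{eq-sizeK}). If $\alpha(G)\le k$, then the bound is exact by (\ref{eq-dKP}). Otherwise it is at most $n\le\rho\,\alpha(G)$, since $(nI-J)+nA_G\in\MK^{(0)}_n$. For the upper bound in (ii), take $P=\STAB(G)$ if $\rho<4$, and otherwise apply Proposition \ref{prop-upper} with $k=\lceil16n/\rho^2\rceil$.
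\end{proof}

Finally we consider standard quadratic programs, that is, the minimization of $x^TZx$ over the simplex $\Delta_n=\{x\in\oR^n_+:\sum_ix_i=1\}$. Say that a convex cone $\MK\subseteq\COP_n$ has {\em error at most $\delta$} if
\[
\sup\{\mu: Z-\mu J\in\MK\}\ge\min_{x\in\Delta_n}x^TZx-\delta\quad\text{for all }Z\in\MS^n\text{ with entries in }[0,1].
\]
Bomze and de Klerk \cite{BdK} showed that $\MK^{(r)}_n$ has error at most $1/(r+1)$. By (\ref{eq-sizeK}), error $\delta$ is thus achieved with size $(\delta n)^{O(1/\delta)}$ when $2/n\le\delta\le1$. This cannot be improved.

\begin{coro}\label{cor-stqp}
There are absolute constants $c',C>0$ such that, for $C/n\le\delta\le1/C$, every convex cone $\MK\subseteq\COP_n$ with error at most $\delta$ satisfies $\sxc(\MK)\ge(\delta n)^{c'/\delta}$.
\end{coro}

\begin{proof}
Set $k=\lfloor1/(2\delta)\rfloor$ and let $\alpha(G)\le k$. By \cite{MS}, the minimum of $x^T(I+A_G)x$ over $\Delta_n$ is $1/\alpha(G)\ge1/k$. So the above supremum is at least $1/(2k)$ for $Z=I+A_G$, which gives $\vartheta_\MK(G)\le2k\le k(n/k)^{1/2}$ if $C$ is large. Now apply Theorem \ref{theo-cop} with $\varepsilon=1/2$.
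\end{proof}

\end{document}
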